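\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.54cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,chngcntr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\bs}{b}
\DeclareMathOperator{\I}{I}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}

\title{Bases for the automorphism groups of finite geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A base for a permutation group is a sequence of points with trivial pointwise stabiliser.
We bound the base size of the full automorphism group of a finite geometry, with no assumption of transitivity.
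For projective planes, and for all thick generalised polygons, we prove that it is at most an absolute constant.
In particular, a projective plane of order $n$ has at most $n^{O(1)}$ collineations, improving the classical bound $n^{O(\log\log n)}$.
We also prove that the base size is $O(\log v/\log k)$ for every Steiner system $S(2,k,v)$ with $3\leqslant k<v$, and $O(\log v/\log(v/k))$ for every symmetric $2$-$(v,k,\lambda)$ design with $3\leqslant k\leqslant v/2$.
Projective spaces show that these bounds are best possible.
\end{abstract}

\counterwithout{theorem}{section}

\section{Introduction}

Let $G$ be a group acting faithfully on a finite set $\Omega$ of size $N$.
Given a sequence $(\gamma_1,\ldots,\gamma_l)$ in $\Omega$, write $G_i$ for the pointwise stabiliser of its first $i$ terms.
The sequence is a \emph{base} if $G_l=1$, and an \emph{irredundant base} if
\[ G=G_0>G_1>\cdots>G_l=1. \]
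Write $\bs(G)$ for the least length of a base and $\I(G)$ for the greatest length of an irredundant base.
With all logarithms to base $2$, we have $|G|\leqslant N^{\bs(G)}$ and $\bs(G)\leqslant\I(G)\leqslant\log|G|$.

Much is known about these invariants when $G$ is primitive.
Liebeck \& Shalev \cite{LS} proved the conjecture of Cameron \& Kantor \cite{CK} that $\bs(G)$ is bounded for almost simple groups in non-standard actions.
Kelsey \& Roney-Dougal \cite{KR} showed that $\I(G)<5\log N$ unless $G$ is large base.
For almost simple groups of Lie type, Gill \& Liebeck \cite{GL} bounded $\I(G)$ by a polynomial in the rank plus the length of a longest chain of subfields.
Roney-Dougal \& Wu \cite{RW} considered $\mathrm{S}_v$ acting on the cosets of a primitive maximal subgroup $H\neq\mathrm{A}_v$.
Using Mar\'oti's bounds \cite{Mar} on $|H|$, they proved that irredundant bases have length $O((\log v)^2)$, apart from two families for which the bound is $O(\sqrt v)$.

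A long-standing programme of Babai \cite{Bab15,Bab18} seeks bounds of the same strength when the hypothesis of primitivity is replaced by the regularity of a combinatorial structure on which the group acts.
The basic example is a projective plane of order $n$.
If $H$ is the pointwise stabiliser of a quadrangle, then the fixed points and lines of any subgroup of $H$ form a subplane.
By a theorem of Bruck \cite{Bru}, a proper subplane has order at most $\sqrt n$.
Hence $\I(H)\leqslant\log\log n$, and the plane has at most $n^{O(\log\log n)}$ collineations; see Miller \cite{Mil}.
To our knowledge, this has remained the best general bound.
It cannot be improved by a better estimate of $\I(H)$, since $\I(H)=\log\log n$ for the Desarguesian plane of order $2^{2^e}$.
For Steiner systems $S(2,k,v)$, Babai \& Wilmes \cite{BW} and Chen, Sun \& Teng \cite{CST} independently obtained bases of size $O(\log v)$.
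We know of no published polylogarithmic bound that is valid for all symmetric designs.

In this article we obtain the optimal order of magnitude for each of these families.
Recall that a \emph{$2$-$(v,k,\lambda)$ design} consists of $v$ points and a family of $k$-subsets, called blocks, such that any two points lie in exactly $\lambda$ blocks.
It is a \emph{Steiner system} $S(2,k,v)$ if $\lambda=1$, and \emph{symmetric} if it has exactly $v$ blocks.
A \emph{thick generalised $m$-gon} is a bipartite graph of diameter $m$, girth $2m$ and minimum degree at least $3$.
The case $m=3$ is that of projective planes.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $G$ is the automorphism group of a finite thick generalised $m$-gon with $m\geqslant3$, acting on vertices, then $\bs(G)\leqslant c$.
\item If $G$ is the automorphism group of a Steiner system $S(2,k,v)$ with $3\leqslant k<v$, acting on points, then
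\[ \bs(G)\leqslant c\,\frac{\log v}{\log k}. \]
\item If $G$ is the automorphism group of a symmetric $2$-$(v,k,\lambda)$ design with $3\leqslant k\leqslant v/2$, acting on points and blocks, then
\[ \bs(G)\leqslant c\,\frac{\log v}{\log (v/k)}. \]
\end{enumerate}
Up to the value of $c$, the bounds in (ii) and (iii) are attained by projective spaces of every dimension at least $2$ over every finite field.
\end{theorem}

The condition $k\leqslant v/2$ in (iii) can be arranged by complementing the blocks.
Each of the three parts applies to projective planes, and gives the following analogue of the Cameron--Kantor conjecture.

\begin{corollary}\label{cor:planes}
There is an absolute constant $c_1\in\mathbb{N}$ such that every projective plane of order $n$ has at most $n^{c_1}$ collineations.
The probability that $c_1+1$ random points form a base for the collineation group is $1-O(1/n)$.
\end{corollary}

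\begin{remark}\label{rem:constants}
Theorem~\ref{thm:main} depends on the classification of finite simple groups, and the constant that we obtain is very large.
In particular, we do not show that the Desarguesian plane has the most collineations, and we do not obtain a polynomial-time isomorphism test.
Without the classification, we show that a nilpotent collineation group fixing a quadrangle pointwise has order less than $n^2$, and that every soluble collineation group has order less than $n^{15}$.
\end{remark}

Theorem~\ref{thm:main} also extends the $O((\log v)^2)$ bound of \cite{RW} to point stabilisers that need not be maximal, or even transitive.

\begin{corollary}\label{cor:sym}
Let $H\leqslant\mathrm{S}_v$ be any group of automorphisms of a design as in Theorem~\ref{thm:main}(ii) or (iii), and put $q=k$ or $q=v/k$ respectively.
Then every irredundant base for $\mathrm{S}_v$ on the cosets of $H$ has length at most $1+c(\log v)^2/\log q$.
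\end{corollary}

To prove Theorem~\ref{thm:main}, we first bound the nilpotent subgroups of $G$ and then pass to $G$ itself.
Two of the ingredients are general results on permutation groups.
The first sharpens the bound $|G|\leqslant N^{\I(G)}$ for nilpotent groups, by taking account of how many points each group in the stabiliser chain fixes.

\begin{theorem}\label{thm:nilpotent}
Every non-trivial finite nilpotent permutation group $P$ has an irredundant base $(\gamma_1,\ldots,\gamma_l)$ such that
\[ |P|\leqslant f_1f_2\cdots f_l, \]
where $f_i$ is the number of fixed points of $P_{\gamma_1,\ldots,\gamma_i}$.
\end{theorem}

Equality holds when $P$ is regular, and the conclusion fails for $\mathrm{S}_3$ on three points.

\begin{theorem}\label{thm:reduction}
Let $G$ be a permutation group of degree $N$, and let $1\leqslant d\leqslant\log N$.
Suppose that
\begin{enumerate}[label=(\alph*)]
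\item every non-identity element of $G$ fixes at most $N^{1-1/d}$ points, and
\item every nilpotent subgroup of $G$ has order at most $N^d$.
\end{enumerate}
Then $\bs(G)=O(d^2)$. Suppose in addition that
\begin{enumerate}[label=(\alph*),start=3]
\item every subgroup of $G$ whose orbits all have size at most $N^{1/20}$ has a base of size at most $d$.
\end{enumerate}
Then $\bs(G)=O(d)$.
\end{theorem}

All implied constants in this article are absolute.
We prove Theorem~\ref{thm:nilpotent} in \S\ref{sec:nilpotent} and Theorem~\ref{thm:reduction} in \S\ref{sec:reduction}.
We verify the hypotheses of Theorem~\ref{thm:reduction} for polygons in \S\ref{sec:polygons} and for designs in \S\ref{sec:designs}, and deduce Theorem~\ref{thm:main} and its corollaries in \S\ref{sec:final}.

\counterwithin{theorem}{section}

\section{Irredundant bases of nilpotent groups}\label{sec:nilpotent}

In this section, we prove Theorem~\ref{thm:nilpotent} and two lemmas for use in \S\ref{sec:designs}.
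We start with a standard observation.

\begin{lemma}\label{lem:blocks}
Let $O$ be an orbit of a finite nilpotent group $P$, and let $x\in O$.
There are blocks of imprimitivity $\{x\}=B_0\subset B_1\subset\cdots\subset B_s=O$ with the following property.
For each $j\geqslant1$ and each $y\in B_j$, the group $P_y$ stabilises every translate of $B_{j-1}$ contained in $B_j$.
\end{lemma}

\begin{proof}
Choose a series $P_x=H_0\lhd H_1\lhd\cdots\lhd H_s=P$ and put $B_j=x^{H_j}$.
The translates of $B_{j-1}$ in $B_j$ are the orbits of $H_{j-1}$ on $B_j$.
If $y\in B_j$, then $P_y$ is $H_j$-conjugate to $P_x$, so $P_y\leqslant H_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nilpotent}]
We use induction on $|P|$.
Choose $\gamma_1$ in an orbit $O$ with $|O|>1$, and take $B_0,\ldots,B_s$ as in Lemma~\ref{lem:blocks} with $x=\gamma_1$.

Suppose that $\gamma_1,\ldots,\gamma_i$ have been chosen, and that their pointwise stabiliser $P_i$ acts non-trivially on $O$.
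Let $j\geqslant1$ be least such that $P_i$ moves a point of $B_j$, and let $\gamma_{i+1}$ be such a point.
Then $P_i$ fixes $B_{j-1}$ pointwise, and stabilises the translate of $B_{j-1}$ containing $\gamma_{i+1}$.
Hence
\[ 1<|P_i:P_{i+1}|\leqslant|B_{j-1}|\leqslant f_i. \]
The process stops at some $i=e$ for which $P_e$ fixes $O$ pointwise.
Then $|P:P_1|=|O|\leqslant f_e$, and so $|P:P_e|\leqslant f_1\cdots f_e$.
If $P_e\neq1$, we append the irredundant base for $P_e$ given by induction.
\end{proof}

The next lemma says that, in a nilpotent group, fixing a single point produces an invariant set of any desired size, up to a factor of $3$.

\begin{lemma}\label{lem:parts}
Let a finite nilpotent group $Q$ act on a finite set $\cW$, and let $1\leqslant\sigma\leqslant|\cW|/2$.
There is a family $\mathcal{S}_\sigma$ of disjoint subsets of $\cW$, each with size in $[\sigma,3\sigma)$ and together covering at least half of $\cW$, such that $Q_x$ stabilises $S$ whenever $x\in S\in\mathcal{S}_\sigma$.
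\end{lemma}

\begin{proof}
If a set of size at least $\sigma$ is partitioned into pieces of size at most $\sigma$, then the pieces can be grouped into sets with sizes in $[\sigma,3\sigma)$.
Indeed, we form sets with sizes in $[\sigma,2\sigma)$ greedily, and add any remaining pieces to the last one.

For each orbit of size greater than $\sigma$, take blocks as in Lemma~\ref{lem:blocks} and choose $j$ with $|B_{j-1}|\leqslant\sigma<|B_j|$.
Apply the grouping to each translate of $B_j$, partitioned into translates of $B_{j-1}$.
If the remaining orbits cover at least $\sigma$ points, apply the grouping to their union, with the orbits as pieces.
Otherwise, discard them.
\end{proof}

\begin{lemma}\label{lem:telescope}
Let a finite nilpotent group $P$ act on finite sets $\cP$ and $X$, and let $\theta>0$.
Suppose that every non-trivial $Q\leqslant P$ has an orbit $O\subseteq\cP$ with $|O|>1$ such that $Q_x$ fixes a point of $O$ for at least $\theta|X|$ elements $x\in X$.
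Then $|P|\leqslant|X|^{1/\theta}$.
\end{lemma}

\begin{proof}
Given $Q$ and $O$, let $Q^*$ be a maximal subgroup of $Q$ containing the stabiliser of a point of $O$.
Since $Q^*$ is normal in $Q$, it contains the stabiliser of every point of $O$.
Thus $Q_x\leqslant Q^*$ for at least $\theta|X|$ elements $x$.
Define $P=Q_0>Q_1>\cdots>Q_s=1$ by $Q_i=Q_{i-1}^*$.
For every $x\in X$,
\[ \log|X|\geqslant\log|P:P_x|=\sum_{i=1}^s\Bigl(\log|Q_{i-1}:Q_i|-\log|(Q_{i-1})_x:(Q_i)_x|\Bigr). \]
The $i$th summand is non-negative, and equals $\log|Q_{i-1}:Q_i|$ if $(Q_{i-1})_x\leqslant Q_i$.
Averaging over $x$ gives $\log|X|\geqslant\theta\log|P|$.
\end{proof}

\section{From nilpotent subgroups to the whole group}\label{sec:reduction}

In this section, we prove Theorem~\ref{thm:reduction}.
We need three known results.
The classification of finite simple groups enters this article only through the second and third.

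\begin{lemma}\label{lem:facts}
\begin{enumerate}[label=(\roman*)]
\item A finite soluble group $S$ with Fitting subgroup $F$ satisfies $|S|\leqslant|F|^{13/4}$.
\item There is a constant $c_0\geqslant1$ such that every non-abelian finite simple group $T$, other than $\mathrm{A}_n$ with $n\geqslant7$, has a Sylow subgroup $P$ with $|\Aut(T)|\leqslant|P|^{c_0}$.
\item If every non-identity element of $H\leqslant\mathrm{S}_D$ moves at least $\log D$ points, then $|H|\leqslant2^{10D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Gasch\"utz's theorem, $S/F$ acts faithfully and completely reducibly on $F/\Phi(S)$.
The theorem of P\'alfy \cite{Pal} and Wolf \cite{Wol} then gives $|S/F|\leqslant|F/\Phi(S)|^{9/4}$, which proves (i).
For (ii), the group $T$ is $2$-generated \cite{AG}, so $|\Aut(T)|\leqslant|T|^2$.
With finitely many exceptions, $T$ is of Lie type and the order formulae give $|T|<|P|^3$ for a Sylow subgroup $P$ in the defining characteristic.
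Part (iii) is due to Kempe, Pyber \& Shalev \cite[Theorem~A]{KPS}.
\end{proof}

The following construction is a variant of the characteristic series of Babai \& Beals \cite{BB}.

\begin{lemma}\label{lem:structure}
Suppose that every nilpotent subgroup of the finite group $G$ has order at most $w$.
Then $G$ has a normal subgroup $M$ such that $|M|\leqslant w^{4c_0}$ and $G/M$ embeds in $\mathrm{S}_D$ for some $D\leqslant4\log w$.
\end{lemma}

\begin{proof}
Let $R$ be the soluble radical of $G$.
The socle of $G/R$ is a direct product of non-abelian simple groups $T_i$, and has trivial centraliser in $G/R$.
Call $T_i$ \emph{large} if $T_i\cong\mathrm{A}_{n_i}$ with $n_i\geqslant7$.
In that case, let $\Delta_i$ be the set of the $n_i$ subgroups of index $n_i$ in $T_i$, on which $\Aut(T_i)$ acts faithfully.
Otherwise, let $\Delta_i=\{T_i\}$.
The group $G$ acts by conjugation on $\Delta=\bigcup_i\Delta_i$.
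Let $M$ be the kernel of this action, and let $D=|\Delta|$.

The group $M/R$ normalises each $T_i$ and centralises the large ones.
It therefore embeds in the product of the groups $\Aut(T_i)$ with $T_i$ not large.
For these $i$, choose $P_i\leqslant T_i$ as in Lemma~\ref{lem:facts}(ii), and let $S$ be the preimage of $\prod P_i$ in $G$.
Then $S$ is soluble, so $|S|\leqslant w^4$ by Lemma~\ref{lem:facts}(i).
Hence
\[ |M|\leqslant|R|\prod|P_i|^{c_0}\leqslant|S|^{c_0}\leqslant w^{4c_0}. \]
Finally, every $T_i$ has even order, and $\mathrm{A}_n$ has a subgroup of order $4^{\lfloor n/4\rfloor}$.
So each $T_i$ has a $2$-subgroup of order at least $2^{|\Delta_i|/4}$.
Considering a Sylow $2$-subgroup of $G$, we find that $2^{D/4}\leqslant w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We begin with the usual probabilistic argument, as in \cite{LS}.
Let $Y$ be a non-empty subset of $G\setminus\{1\}$.
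By (a), the expected number of elements of $Y$ fixing $j$ independent random points is at most $|Y|N^{-j/d}$.
Hence
\begin{equation}\label{eq:avoid}
\text{some set of at most } 1+d\,\frac{\log|Y|}{\log N}\text{ points has pointwise stabiliser disjoint from }Y.
\end{equation}
Let $\beta(\tau)$ be the largest base size of a subgroup of $G$ of order at most $N^\tau$.
By \eqref{eq:avoid}, $\beta(\tau)\leqslant1+d\tau$.
If (c) holds, then $\beta(\tau)\leqslant20\tau+d$.
Indeed, we can pass to the stabiliser of a point in an orbit of size greater than $N^{1/20}$ at most $20\tau$ times, after which (c) applies.

Take $M$ and $D$ as in Lemma~\ref{lem:structure}, with $w=N^d$.
Let $H$ be the pointwise stabiliser in $G$ of a base for $M$ of size at most $\beta(4c_0d)$.
Then $H\cap M=1$, so we may regard $H$ as a subgroup of $\mathrm{S}_D$, and we may assume that $D\geqslant2$.
Let $Y$ be the set of non-identity elements of $H$ that move fewer than $\log D$ of these $D$ points.
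Since $D\leqslant4d\log N\leqslant4(\log N)^2$, we have
\[ |Y|\leqslant D^{2\log D}=N^{O(1)}. \]
By \eqref{eq:avoid}, fixing $O(d)$ further points of the original domain leaves a subgroup $K\leqslant H$ disjoint from $Y$.
Lemma~\ref{lem:facts}(iii) gives $|K|\leqslant2^{10D}\leqslant N^{40d}$.
Therefore
\[ \bs(G)\leqslant\beta(4c_0d)+O(d)+\beta(40d), \]
and both conclusions follow.
\end{proof}

\section{The polygon case}\label{sec:polygons}

In this section, we prove Theorem~\ref{thm:main}(i).
We shall see that the numbers $f_i$ in Theorem~\ref{thm:nilpotent} grow doubly exponentially, so that their product is polynomial in the last of them.

Let $\Gamma$ be a finite thick generalised $m$-gon with $m\geqslant3$, and let $N$ be its number of vertices.
We use the following standard facts, for which see \cite[Chapter~1]{VM} and \cite[\S6.5]{BCN}.
The vertices in the two parts, called points and lines, have degrees $t+1$ and $s+1$ respectively, where $s,t\geqslant2$.
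The pair $(s,t)$ is the \emph{order} of $\Gamma$.
By the Feit--Higman theorem, $m\in\{3,4,6,8\}$.
If $m=3$, then $s=t$ and $N=2(s^2+s+1)$.
If $m$ is even, then:
\begin{itemize}
\item there are $(s+1)g(st)$ points and $(t+1)g(st)$ lines, where $g(x)=1+x+\cdots+x^{m/2-1}$;
\item $s\leqslant t^3$ and $t\leqslant s^3$, by the inequalities of Higman and of Haemers \& Roos;
\item all eigenvalues of $\Gamma$ other than $\pm\sqrt{(s+1)(t+1)}$ have modulus at most $\sqrt s+\sqrt t$.
\end{itemize}
In every case, $st\leqslant N\leqslant(st)^5$.

We also need the mixing lemma (see \cite{Hae}).
Consider a connected biregular bipartite graph with $e$ edges and second largest eigenvalue $\vartheta\geqslant0$.
If $A$ and $B$ are subsets of the two parts, of densities $\alpha$ and $\beta$, then the number $e(A,B)$ of edges between them satisfies
\begin{equation}\label{eq:mixing}
|e(A,B)-\alpha\beta e|\leqslant\vartheta\sqrt{|A||B|(1-\alpha)(1-\beta)}.
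\end{equation}

Sharper bounds than the next one are known for each $m$; see \cite[\S1.8]{VM}.
We include a short proof of the form that we need.

\begin{lemma}\label{lem:subpolygon}
Let $\Gamma'$ be a proper induced subgraph of $\Gamma$ that is a thick generalised $m$-gon, with order $(s',t')$ and $N'$ vertices.
Then $s't'\leqslant16(st)^{3/4}$ and $N'\leqslant17N^{19/20}$.
\end{lemma}

\begin{proof}
If $m=3$, then $s'\leqslant\sqrt s$ by \cite{Bru}, and both bounds follow.
Let $m$ be even, and put $\xi=g(s't')/g(st)<1$.
Since $g(x)/(1+x)$ is non-decreasing for $x\geqslant0$,
\[ \xi\leqslant\frac{1+s't'}{1+st}\leqslant\min\left\{\frac{s'+1}{s+1},\frac{t'+1}{t+1}\right\}. \]
Apply \eqref{eq:mixing} to the points and lines of $\Gamma'$.
Their densities $\alpha=\xi(s'+1)/(s+1)$ and $\beta=\xi(t'+1)/(t+1)$ are at least $\xi^2$, so $1-\alpha$ and $1-\beta$ are at most $2(1-\xi)$.
Moreover, $e(A,B)=(s'+1)(t'+1)g(s't')$ and $\alpha\beta e=\xi\,e(A,B)$.
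Hence
\[ (1-\xi)\sqrt{(s'+1)(t'+1)}\leqslant2(1-\xi)(\sqrt s+\sqrt t), \]
which gives $s't'\leqslant16\max\{s,t\}\leqslant16(st)^{3/4}$.
Finally, $N'/N\leqslant\xi\leqslant17(st)^{-1/4}\leqslant17N^{-1/20}$.
\end{proof}

\begin{proposition}\label{prop:polygons}
The base size of $\Aut(\Gamma)$ is bounded by an absolute constant.
\end{proposition}

\begin{proof}
We may assume that $N$ is large.
A generalised $m$-gon is thick if and only if it contains a cycle of length $2m+2$ \cite[\S1.3]{VM}.
Let $H$ be the pointwise stabiliser of such a cycle in $\Gamma$.
Since $m\leqslant8$, it suffices to bound $\bs(H)$.

The fixed vertices of any subgroup of $H$ induce a generalised $m$-gon, because geodesics of length less than $m$ are unique \cite[\S4.4]{VM}.
This $m$-gon contains our cycle, and so is thick.
By Lemma~\ref{lem:subpolygon}, every non-identity element of $H$ therefore fixes at most $17N^{19/20}\leqslant N^{1-1/41}$ vertices.

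Let $1\neq P\leqslant H$ be nilpotent, and take an irredundant base for $P$ as in Theorem~\ref{thm:nilpotent}.
The fixed vertices of the successive stabilisers form a strictly increasing chain $\Gamma_1\subset\cdots\subset\Gamma_l=\Gamma$ of thick generalised $m$-gons.
Let $\Gamma_i$ have order $(s_i,t_i)$, and put $a_i=\log(s_it_i)$.
By Lemma~\ref{lem:subpolygon}, $a_{i-1}\leqslant4+\frac34a_i$, which is at most $\frac78a_i$ when $a_i\geqslant32$.
The integers $s_it_i$ are distinct, so only boundedly many of the $a_i$ are less than $32$.
Hence
\[ \log|P|\leqslant\sum_i\log f_i\leqslant5\sum_ia_i\leqslant40a_l+O(1)\leqslant41\log N. \]
Thus $H$ satisfies (a) and (b) of Theorem~\ref{thm:reduction} with $d=41$.
\end{proof}

\section{The design case}\label{sec:designs}

In this section, we verify the three hypotheses of Theorem~\ref{thm:reduction} for designs.
The fixed points of a subgroup need no longer form a subdesign, so we shall use Lemma~\ref{lem:telescope} in place of Theorem~\ref{thm:nilpotent}.

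Let $G$ be as in Theorem~\ref{thm:main}(ii) or (iii), and let $\cP$ be the set of points.
In the Steiner case, put $q=k$ and $\cW=\cP$, and call the blocks \emph{lines}.
In the symmetric case, put $q=v/k$ and let $\cW$ be the set of blocks.
In both cases $|\cW|=v$, and we write
\[ \kappa=\log v/\log q\geqslant1. \]
In a Steiner system, every point lies on $r=(v-1)/(k-1)\geqslant k$ lines, so $v\geqslant k^2-k+1$.
In a symmetric design, every point lies in $k$ blocks, any two blocks share $\lambda$ points, and $\lambda v=k^2-k+\lambda\leqslant k^2$, so $k\geqslant q$ and $\lambda\leqslant k/2$.
In both cases $v\geqslant q^2/2$.

\begin{lemma}\label{lem:fixity}
Every non-identity $g\in G$ fixes at most $3v/q$ elements of $\cP$ and at most $3v/q$ elements of $\cW$.
\end{lemma}

\begin{proof}
This is well known. Let $g$ fix $f$ points.
In the Steiner case, let $y$ be a point moved by $g$.
At most one line through $y$ is fixed, and every other line through $y$ contains at most one fixed point.
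So $f\leqslant(k-1)+(r-1)\leqslant2r\leqslant3v/k$.

In the symmetric case, the incidence matrix is invertible, so $g$ fixes exactly $f$ blocks.
If $B$ is one of the other $v-f$ blocks, then its fixed points lie in $B\cap B^g$, so there are at most $\lambda$ of them.
The incidence graph has second largest eigenvalue $\sqrt{k-\lambda}$.
Applying \eqref{eq:mixing} to the fixed points and the moved blocks gives
\[ (k-\sqrt{k-\lambda})\,\frac{f(v-f)}{v}\leqslant\lambda(v-f). \]
Hence $f\leqslant k^2/(k-\sqrt k)\leqslant3k$.
\end{proof}

For the rest of this section, we assume that $q\geqslant q_0$, where $q_0$ is a sufficiently large absolute constant.

\subsection{Random relations and multisets}

We say that a random object has \emph{cost} $\ell$ if it is a $G$-equivariant function of a uniformly random element $x\in(\cP\times\cW)^\ell$.
Such an object is invariant under $G_x$.

We first define a relation $\sim$ between $\cP$ and $\cW$, of cost at most $1$.
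In the symmetric case, let $\sim$ be incidence, and put $\pi=k/v$.
In the Steiner case, choose a uniformly random point $z$, write $y\sim w$ if $y,w,z$ are distinct and collinear, and put $\pi=(k-2)/v$.
Thus $\Prob(y\sim w)=\pi$ for distinct points $y,w$ of a Steiner system.
In both cases,
\begin{equation}\label{eq:pi}
\pi\leqslant1/q\qquad\text{and}\qquad\pi v\geqslant q-2.
\end{equation}
Moreover, for all distinct $w,w'\in\cW$,
\begin{equation}\label{eq:relation}
\pi(v-1)\leqslant\sum_{y\in\cP}\Prob(y\sim w)\leqslant\pi v,\qquad
\sum_{y\in\cP}\Prob(y\sim w\text{ and }y\sim w')\leqslant\pi^2v,
\end{equation}
since the last sum is $\lambda$ in the symmetric case and $\pi(k-3)$ in the Steiner case.
The same bounds hold with the roles of $\cP$ and $\cW$ exchanged.
For $S\subseteq\cW$, let $\nu_S(y)$ be the number of $w\in S$ with $y\sim w$.
Expanding the square and using \eqref{eq:relation}, we obtain
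\begin{equation}\label{eq:variance}
\sum_{y\in\cP}\E\bigl(\nu_S(y)-\pi|S|\bigr)^2\leqslant\pi v|S|+2\pi^2|S|^2\leqslant2\pi v|S|.
\end{equation}

We regard a multiset on $\cP$ or $\cW$ as a collection of distinguishable \emph{particles}, each located at an element.
A random multiset is \emph{$\delta$-uniform} if, for all elements $y$ and $y'$, equal or not,
\begin{itemize}
\item the expected number of particles at $y$ is $\delta$, and
\item the expected number of ordered pairs of distinct particles, the first at $y$ and the second at $y'$, is at most $8\delta^2$.
\end{itemize}
In the Steiner case, the next construction follows the iterated cones and second moment estimates of \cite{BW,CST}.

\begin{lemma}\label{lem:uniform}
Let $1/v\leqslant\delta^*\leqslant1$.
On each of $\cP$ and $\cW$, there is a $\delta$-uniform multiset of cost at most $3\kappa$, for some $\delta$ with $\delta^*/q<\delta\leqslant\delta^*$.
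\end{lemma}

\begin{proof}
In the symmetric case, take the set of points common to $j$ independent random blocks.
It contains a given point with probability $q^{-j}$, and two given points with probability $(\lambda/v)^j\leqslant q^{-2j}$.
The least $j$ with $q^{-j}\leqslant\delta^*$ is at most $\kappa+1$.
The construction on $\cW$ is dual.

In the Steiner case, let $U_0$ consist of one particle at a random point.
To obtain $U_{j+1}$, take a new independent copy of $\sim$ and replace each particle of $U_j$, located at $w$ say, by one particle at each $y$ with $y\sim w$.
The expected number of particles of $U_j$ at any point is $\delta_j=h^j/v$, where $h=\pi(v-1)$.
Note that $\sqrt q\leqslant h<q$.

Let $u_j\delta_j^2$ be the maximum over $y,y'$ of the expected number of ordered pairs of distinct particles of $U_j$ at $y$ and $y'$, so that $u_0=0$.
Every point is related to at most $k-2=\pi v$ others.
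So, in $U_{j+1}$, pairs with different parents contribute at most $u_j\delta_j^2(\pi v)^2$.
Pairs with the same parent occur only if $y\neq y'$, and contribute at most $\delta_j\pi^2v$ by \eqref{eq:relation}.
Hence
\[ u_{j+1}\leqslant(1-1/v)^{-2}(u_j+h^{-j}). \]
As $v$ is large and $h\geqslant2$, it follows that $u_j\leqslant8$ for all $j\leqslant\log v$.
Now take the largest $j$ with $\delta_j\leqslant\delta^*$.
Then $j\leqslant\log v/\log h\leqslant2\kappa$, and $U_j$ has cost $j+1$.
\end{proof}

\subsection{Nilpotent subgroups}

Our aim is to single out exactly one point of an orbit, with probability bounded away from zero.
Lemma~\ref{lem:uniform} controls densities only up to a factor of $q$.
We use Lemma~\ref{lem:parts} to make the remaining adjustment.

\begin{proposition}\label{prop:nilpotent-design}
Every nilpotent subgroup of $G$ has order $v^{O(\kappa)}$.
\end{proposition}

\begin{proof}
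Let $X=(\cP\times\cW)^\ell$, where $\ell=\lceil6\kappa\rceil+2$, and let $1\neq Q\leqslant G$ be nilpotent.
By Lemma~\ref{lem:telescope}, it suffices to find a $Q$-orbit $O\subseteq\cP$ with $|O|>1$ such that, for uniformly random $x\in X$, the group $Q_x$ fixes a point of $O$ with probability at least a positive absolute constant.
Put $A=384$ and $\varepsilon=10^{-3}$.

\medskip\noindent\emph{Step 1: choice of the orbit.}
Let $\Sigma$ be the set of powers of $2$ in $[A/\pi,v/2]$, which is non-empty by \eqref{eq:pi}.
For $\sigma\in\Sigma$, take $\mathcal{S}_\sigma$ as in Lemma~\ref{lem:parts}.
Choose a uniformly random element of $\cW$, independently of $\sim$.
Let $S_\sigma$ be the member of $\mathcal{S}_\sigma$ that contains it, or the empty set if there is none.
Then
\begin{equation}\label{eq:S}
|S_\sigma|<3\sigma,\qquad\E|S_\sigma|\geqslant\sigma/2,\qquad\Prob(w\in S_\sigma)\leqslant3\sigma/v\quad\text{for all }w\in\cW.
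\end{equation}
For $y\in\cP$, define
\[ \psi(y)=\sum_{\sigma\in\Sigma}\frac{\E\bigl(\nu_{S_\sigma}(y)-\pi|S_\sigma|\bigr)^2}{(\pi\sigma)^2}. \]
By \eqref{eq:variance}, the mean of $\psi$ on $\cP$ is at most $\sum_{\sigma}6/(\pi\sigma)\leqslant12/A$.
By Lemma~\ref{lem:fixity}, $Q$ moves at least half of the points.
So there is a $Q$-orbit $O$ with $|O|>1$ on which the mean of $\psi$ is at most $24/A=1/16$.
Together with \eqref{eq:S}, this shows that for every $\sigma\in\Sigma$,
\begin{equation}\label{eq:moments}
\sum_{y\in O}\E\,\nu_{S_\sigma}(y)\geqslant\tfrac14\pi\sigma|O|,\qquad
\sum_{y\in O}\E\,\nu_{S_\sigma}(y)^2\leqslant16(\pi\sigma)^2|O|.
\end{equation}

\medskip\noindent\emph{Step 2: choice of the densities.}
If $|O|\leqslant\varepsilon q$, let $V_1=\cP$, with one particle at each point, and let $\delta_1=1$.
Otherwise, let $V_1$ be a $\delta_1$-uniform multiset on $\cP$ given by Lemma~\ref{lem:uniform} with $\delta^*=\varepsilon^2q/|O|$, so that $\delta_1\leqslant\varepsilon$.
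In either case, the number $a=\delta_1|O|$ satisfies
\[ \varepsilon^2<a\leqslant\varepsilon q. \]
Let $V_2$ be a $\delta_2$-uniform multiset on $\cW$ given by Lemma~\ref{lem:uniform} with $\delta^*=\varepsilon^4/(2Aa)$.
Both values of $\delta^*$ lie in $[1/v,1]$, because $q$ is large and $v\geqslant q^2/2$.

For $\sigma\in\Sigma$, the number $\mu=a\delta_2\pi\sigma$ satisfies
\[ \frac{\varepsilon^4\pi\sigma}{2Aq}<\mu\leqslant\frac{\varepsilon^4\pi\sigma}{2A}. \]
The least $\sigma\in\Sigma$ has $\pi\sigma<2A$, and the greatest has $\pi\sigma>\pi v/4\geqslant q/8$.
We may therefore fix the greatest $\sigma\in\Sigma$ with $\mu\leqslant\varepsilon^4$, and then
\begin{equation}\label{eq:mu}
\varepsilon^4/(16A)\leqslant\mu\leqslant\varepsilon^4.
\end{equation}
Write $S=S_\sigma$.
We construct $V_1$, $V_2$, $S$ and $\sim$ from disjoint sets of coordinates of $x$.
They are then independent, and each is invariant under $Q_x$.

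\medskip\noindent\emph{Step 3: isolating a point.}
Let $Z$ be the number of pairs consisting of a particle of $V_1$ at some $y\in O$ and a particle of $V_2$ at some $w\in S$, with $y\sim w$.
If $Z=1$, then $Q_x$ fixes the unique point $y$ that occurs.
By \eqref{eq:moments},
\[ \E Z=\delta_1\delta_2\sum_{y\in O}\E\,\nu_S(y)\geqslant\mu/4. \]
The quantity $Z(Z-1)$ counts ordered choices of two distinct such pairs, and these are of three kinds.

First, suppose that the two pairs share no particle.
By the Cauchy--Schwarz inequality and \eqref{eq:moments}, the expected number of choices is at most
\[ 64\delta_1^2\delta_2^2\,\E\Bigl(\sum_{y\in O}\nu_S(y)\Bigr)^2\leqslant1024\mu^2. \]
Next, suppose that they share their particle of $V_1$.
The expected number is at most
\[ 8\delta_1\delta_2^2\sum_{y\in O}\E\,\nu_S(y)^2\leqslant128\mu^2/a. \]
Finally, suppose that they share their particle of $V_2$, and that their particles of $V_1$ are at $y$ and $y'$.
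By \eqref{eq:S} and the dual form of \eqref{eq:relation}, the choices with $y\neq y'$ contribute at most
\[ 8\delta_1^2\delta_2|O|^2\cdot\frac{3\sigma}{v}\cdot\pi^2v=24a\pi\mu\leqslant24\varepsilon\mu. \]
There are no choices with $y=y'$ if $V_1=\cP$, and otherwise they contribute at most
\[ 8\delta_1^2\delta_2|O|\cdot\frac{3\sigma}{v}\cdot\pi v=24\delta_1\mu\leqslant24\varepsilon\mu. \]
In total, $\E\,Z(Z-1)\leqslant(1024\varepsilon^4+128\varepsilon^2+48\varepsilon)\mu\leqslant\mu/8$.
Hence, by \eqref{eq:mu},
\[ \Prob(Z=1)\geqslant\E Z-\E\,Z(Z-1)\geqslant\mu/8\geqslant\varepsilon^4/(128A).\qedhere \]
\end{proof}

\subsection{Subgroups with short orbits}

It remains to verify hypothesis (c) of Theorem~\ref{thm:reduction}.
We treat the two kinds of design separately.

\begin{lemma}\label{lem:short-steiner}
In the Steiner case, suppose that every orbit of $H\leqslant G$ on points has size at most $v^{1/20}$.
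Then $\bs(H)=O(\kappa)$.
\end{lemma}

\begin{proof}
Call a pair $(w,y)$ of distinct points \emph{bad} if the line through them contains a point of $y^H$ other than $y$.
For each $y$, there are at most $kv^{1/20}$ such $w$.
Call a point $w$ \emph{good} if there are at most $v/10$ bad pairs $(w,y)$.
Since $k\leqslant\sqrt{2v}$ and $v$ is large, all but at most $10kv^{1/20}\leqslant v/10$ points are good.

Suppose that $K\leqslant H$ fixes every point of a set $F$ of good points, where $1\leqslant|F|\leqslant v/(10k)$.
We claim that $K_z$ fixes at least $k|F|/2$ good points, for some point $z$.
Choose $z$ at random, and let $\sim$ be the corresponding relation.
Consider the pairs $(w,y)$ that are not bad and have $w\in F$, $y$ good and $y\sim w$.
For each of them, $K_z$ fixes the line through $w$ and $z$.
This line meets $y^H$ only in $y$, so $K_z$ fixes $y$.
The expected number of such pairs is at least $0.7\pi v|F|$.
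By \eqref{eq:relation}, the expected number of distinct points $y$ among them is at least
\[ 0.7\pi v|F|-\pi^2v|F|^2\geqslant0.6(k-2)|F|\geqslant k|F|/2. \]
This proves the claim.

Start with the stabiliser of one good point and apply the claim repeatedly.
After $O(\kappa)$ steps, we have a subgroup fixing a set of $\lfloor v/(10k)\rfloor\geqslant v/(20k)$ good points.
One more step gives a subgroup fixing at least $v/40$ points, which is trivial by Lemma~\ref{lem:fixity}.
\end{proof}

\begin{lemma}\label{lem:short-symmetric}
In the symmetric case, suppose that $\kappa>10$ and that every orbit of $H\leqslant G$ on blocks has size at most $v^{1/10}$.
Then $\bs(H)\leqslant10\kappa$.
\end{lemma}

\begin{proof}
Since $q<v^{0.1}$, there is an integer $j\leqslant\kappa$ such that $\delta=q^{-j}$ lies in $(v^{-0.6},v^{-0.5}]$.
Choose $j$ independent random points.
Let $K$ be their pointwise stabiliser in $H$, and let $U$ be the set of blocks that contain them all.
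Then $U$ is $K$-invariant.
It contains a given block with probability $\delta$, and two given blocks with probability at most $\delta^2$.

Fix distinct points $y,y'$, and let $Z$ be the number of blocks in $U$ that contain $y$ but not $y'$.
Its mean is $\mu=(k-\lambda)\delta\geqslant v^{0.3}/2$, and its variance is at most $\mu$.
Let $Z'$ count those blocks $B$ among these for which $U$ contains another member of $B^H$, so that $\E Z'\leqslant\mu v^{0.1}\delta\leqslant\mu v^{-0.4}$.
By the inequalities of Chebyshev and Markov, $Z>\mu/2>Z'$ with probability at least $1-10v^{-0.3}$.
When this happens, $K$ fixes a block that contains $y$ but not $y'$, so $y'\notin y^K$.

Now repeat the experiment ten times independently.
As $v^2(10v^{-0.3})^{10}<1$, there are $10j$ points whose stabiliser in $H$ maps no point to a different point.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:final}

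We now combine the results of the previous sections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is Proposition~\ref{prop:polygons}.
For (ii) and (iii), keep the notation of \S\ref{sec:designs}, and let $N=v$ or $N=2v$ respectively.
We must show that $\bs(G)=O(\kappa)$.

First, suppose that $q\geqslant q_0$.
Put $d=C\kappa$ for a sufficiently large absolute constant $C$.
After increasing $q_0$ if necessary, we have $d\leqslant\log N$.
Hypotheses (a) and (b) of Theorem~\ref{thm:reduction} hold by Lemma~\ref{lem:fixity} and Proposition~\ref{prop:nilpotent-design}.
If $\kappa\leqslant10$, this already gives $\bs(G)=O(d^2)=O(1)$.
If $\kappa>10$, then (c) holds by Lemmas~\ref{lem:short-steiner} and~\ref{lem:short-symmetric}, and so $\bs(G)=O(d)=O(\kappa)$.

Next, suppose that $q<q_0$, so that it suffices to show that $\bs(G)=O(\log v)$.
Babai \& Wilmes \cite{BW} proved that every $S(2,k,v)$ with $3\leqslant k<v$ has a set of $O(\log v)$ points whose individualisation, followed by colour refinement, gives all points distinct colours.
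Such a set is a base.
In a symmetric design, a random block contains exactly one of two given points with probability $2(k-\lambda)/v\geqslant1/q_0$.
By the union bound, some set of $O(\log v)$ blocks separates all pairs of points, and so is a base.

For the last assertion, take the design of lines or of hyperplanes of the projective space of dimension $e\geqslant2$ over a field of order $s$.
Then $v<s^{e+1}$ and $q>s$, so $\kappa\leqslant e+1$.
The group $G$ contains the unitriangular group of order $s^{e(e+1)/2}$, and its orbits have size at most $v$.
Hence $\bs(G)\geqslant\log|G|/\log v\geqslant e/2\geqslant\kappa/3$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:planes} and~\ref{cor:sym}]
If $G$ is the collineation group of a plane of order $n$, then Theorem~\ref{thm:main}(i) gives $|G|\leqslant(n^2+n+1)^c\leqslant n^{c_1}$, where $c_1=\lceil3c\rceil$.
By Lemma~\ref{lem:fixity}, the probability that $c_1+1$ random points are all fixed by some non-identity element is at most $n^{c_1}(3/n)^{c_1+1}=O(1/n)$.

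In Corollary~\ref{cor:sym}, the first stabiliser in an irredundant base is conjugate to $H$, and each further point at least halves its order.
So the length of the base is at most $1+\log|H|$, and $|H|\leqslant v^{c\kappa}$ by Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
We finish by justifying the explicit bounds in Remark~\ref{rem:constants}.
Let $P\neq1$ be a nilpotent collineation group of a plane of order $n$ that fixes a quadrangle pointwise.
Delete one fixed point from a fixed line.
Then $P$ acts faithfully on the remaining $n$ points of that line, and the number of these fixed by a subgroup is the order of its fixed subplane.
Theorem~\ref{thm:nilpotent} and Bruck's theorem give
\[ |P|<n^{1+1/2+1/4+\cdots}=n^2. \]
By Lemma~\ref{lem:facts}(i), a soluble collineation group fixing a quadrangle pointwise has order less than $n^{13/2}$.
The plane has $n^3(n^3-1)(n^2-1)<n^8$ ordered quadrangles, so every soluble collineation group has order less than $n^{15}$.
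\end{remark}

\begin{thebibliography}{99}

\bibitem{AG}
M.~Aschbacher and R.~Guralnick.
Some applications of the first cohomology group.
\emph{J. Algebra}, 90:446--460, 1984.

\bibitem{Bab15}
L.~Babai.
On the automorphism groups of strongly regular graphs II.
\emph{J. Algebra}, 421:560--578, 2015.

\bibitem{Bab18}
L.~Babai.
Group, graphs, algorithms: the graph isomorphism problem.
In \emph{Proc. International Congress of Mathematicians}, volume~4, pages 3319--3336, 2018.

\bibitem{BB}
L.~Babai and R.~Beals.
A polynomial-time theory of black box groups I.
In \emph{Groups St Andrews 1997 in Bath, I}, pages 30--64. Cambridge University Press, 1999.

\bibitem{BW}
L.~Babai and J.~Wilmes.
Quasipolynomial-time canonical form for Steiner designs.
In \emph{Proc. 45th ACM Symposium on Theory of Computing}, pages 261--270, 2013.

\bibitem{BCN}
A.~E. Brouwer, A.~M. Cohen, and A.~Neumaier.
\emph{Distance-Regular Graphs}.
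Springer, 1989.

\bibitem{Bru}
R.~H. Bruck.
Difference sets in a finite group.
\emph{Trans. Amer. Math. Soc.}, 78:464--481, 1955.

\bibitem{CK}
P.~J. Cameron and W.~M. Kantor.
Random permutations: some group-theoretic aspects.
\emph{Combin. Probab. Comput.}, 2:257--262, 1993.

\bibitem{CST}
X.~Chen, X.~Sun, and S.-H. Teng.
Multi-stage design for quasipolynomial-time isomorphism testing of Steiner 2-systems.
In \emph{Proc. 45th ACM Symposium on Theory of Computing}, pages 271--280, 2013.

\bibitem{GL}
N.~Gill and M.~W. Liebeck.
Irredundant bases for finite groups of Lie type.
\emph{Pac. J. Math.}, 322(2):281--300, 2023.

\bibitem{Hae}
W.~H. Haemers.
Interlacing eigenvalues and graphs.
\emph{Linear Algebra Appl.}, 226--228:593--616, 1995.

\bibitem{KR}
V.~Kelsey and C.~M. Roney-Dougal.
On relational complexity and base size of finite primitive groups.
\emph{Pac. J. Math.}, 318(1):89--108, 2022.

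\bibitem{KPS}
J.~Kempe, L.~Pyber, and A.~Shalev.
Permutation groups, minimal degrees and quantum computing.
\emph{Groups Geom. Dyn.}, 1:553--584, 2007.

\bibitem{LS}
M.~W. Liebeck and A.~Shalev.
Simple groups, permutation groups, and probability.
\emph{J. Amer. Math. Soc.}, 12:497--520, 1999.

\bibitem{Mar}
A.~Mar\'oti.
On the orders of primitive groups.
\emph{J. Algebra}, 258(2):631--640, 2002.

\bibitem{Mil}
G.~L. Miller.
On the $n^{\log n}$ isomorphism technique.
In \emph{Proc. 10th ACM Symposium on Theory of Computing}, pages 51--58, 1978.

\bibitem{Pal}
P.~P. P\'alfy.
A polynomial bound for the orders of primitive solvable groups.
\emph{J. Algebra}, 77:127--137, 1982.

\bibitem{RW}
C.~M. Roney-Dougal and P.~Wu.
Irredundant bases for the symmetric group.
arXiv preprint, September 2023.

\bibitem{VM}
H.~Van Maldeghem.
\emph{Generalized Polygons}.
Birkh\"auser, 1998.

\bibitem{Wol}
T.~R. Wolf.
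Solvable and nilpotent subgroups of $\mathrm{GL}(n,q^m)$.
\emph{Canad. J. Math.}, 34:1097--1111, 1982.

\end{thebibliography}

\end{document}
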